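\documentclass[12pt]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Ga}{\mathbb{G}_\mathrm{a}}
\newcommand{\Gm}{\mathbb{G}_\mathrm{m}}
\newcommand{\Qbar}{\overline{\bQ}}
\newcommand{\tF}{\tilde{F}}
\newcommand{\hF}{\hat{F}}
\newcommand{\un}{\mathbf{1}}
\newcommand{\et}{\quad\mbox{and}\quad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ord}{ord}
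\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\wt}{wt}

\begin{document}

\baselineskip=14.5pt

\title[A Lindemann--Weierstrass theorem for CM abelian varieties]
{A Lindemann--Weierstrass theorem for\\ abelian varieties with complex multiplication}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11J85; Secondary 11J82, 11J89, 11J95}

\begin{abstract}
We show that, on an abelian variety with complex multiplication over
$\Qbar$, the exponential of an algebraic tangent vector is a generic
point, unless that vector is tangent to a proper abelian subvariety.
The result extends to the product of a torus with the universal
vectorial extension of such a variety.  It takes the form of a small
value estimate for polynomials of bounded degree.  As a special case,
we obtain the split semi-elliptic Lindemann--Weierstrass conjecture of
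Bertolin and Waldschmidt for curves with complex multiplication.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Let $G$ be a commutative algebraic group of dimension $n\ge 1$, defined
over the field $\Qbar\subset\bC$ of algebraic numbers, of the form
\begin{equation}
 \label{intro:eq:G}
 G=G_0\times G_1
 \quad\text{with}\quad
 0\longrightarrow V\longrightarrow G_1\longrightarrow A\longrightarrow 0,
\end{equation}
where $G_0$ is a torus, $V$ is a vector group and $A$ is an abelian
variety with complex multiplication.  The last condition means that
$\End(A)\otimes\bQ$ contains a commutative semisimple algebra of degree
$2\dim A$.  We do not require $A$ to be simple, and any of $G_0$, $V$,
$A$ may be trivial.  Fix
\begin{equation}
 \label{intro:eq:u}
 u\in(\Lie G)(\Qbar)
 \quad\text{and set}\quad
 \gamma=\exp_G(u)\in G(\bC).
\end{equation}
We ask which algebraic relations hold between the coordinates of
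$\gamma$, and how small a polynomial can be at that point.  There are
two evident sources of relations.  If $u$ is tangent to an algebraic
subgroup, then $\gamma$ lies in that subgroup.  Moreover, any
homomorphism from $G$ to $\Ga$ defined over $\Qbar$ takes an algebraic
value at $\gamma$.  Our main result says that there is no other source.
In its statement, $\|P\|$ denotes the maximum of the absolute values of
the coefficients of $P$.

\begin{thm}
 \label{intro:thm}
Let $G$, $u$ and $\gamma$ be as in \eqref{intro:eq:G} and
\eqref{intro:eq:u}.  Suppose that $\Hom(G,\Ga)=0$ and that $u$ is
tangent to no proper algebraic subgroup of $G$ defined over $\Qbar$.
Then the field $\Qbar(\gamma)$ has transcendence degree $n$ over $\bQ$.

More precisely, let $\xi_1,\dots,\xi_n\in\Qbar(G)$ be algebraically
independent rational functions which are regular at $\gamma$.  Then, for
each integer $D\ge 1$, there exists $c>0$ such that
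\begin{equation}
 \label{intro:thm:eq}
 |P(\xi_1(\gamma),\dots,\xi_n(\gamma))|\ge (2\|P\|)^{-c}
\end{equation}
for every non-zero $P\in\bZ[X_1,\dots,X_n]$ of degree at most $D$.
\end{thm}

For example, if $A$ is simple, then $\exp_A(u)$ has transcendence degree
$\dim A$ for every non-zero algebraic vector $u$.  The inequality
\eqref{intro:thm:eq} shows in addition that $\Qbar(\gamma)$ contains no
Liouville number and, more generally, no $U$-number of Mahler.

The small value estimates of Roy \cite{R2013} and of Nguyen and Roy
\cite{NR} for the group $\Ga\times\Gm$ were designed as steps towards
Schanuel's conjecture, through the criterion of \cite{R2001}.  A proof of
that conjecture was announced by OpenAI in December 2026 (as reported in
\cite[\S3]{Lw}).  We are concerned here with the counterpart of
Schanuel's conjecture for groups with an abelian part, which comes from
the Grothendieck--Andr\'e period conjecture (see \cite{Be1,BW}), in the
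case where the argument of the exponential is algebraic.

When $G$ is a torus, the first assertion of Theorem \ref{intro:thm} is
the theorem of Lindemann and Weierstrass.  When $G$ is a power of one
elliptic curve with complex multiplication, it was proved in 1983 by
Philippon \cite{Ph1} and W\"ustholz \cite{Wu}, after work of Chudnovsky
\cite{Ch}.  Their method uses a one-parameter subgroup which contains the
images of $\gamma$ under many endomorphisms, and in general there is no
such subgroup.  Bertrand and Pillay \cite[\S1.1]{BP} raise the question
for arbitrary commutative groups, record these two cases as the known
ones, and prove an analogue over function fields.  A recent preprint of
Bertolin \cite{Be2} proposes a Tannakian derivation, from the theorem of
Philippon and W\"ustholz, of a joint statement for the exponential
function and one $\wp$-function.  None of the results mentioned so far is
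used in our proof.  In terms of Weierstrass functions, Theorem
\ref{intro:thm} gives the following.

\begin{cor}
 \label{intro:cor}
For $j=1,\dots,r$, let $\wp_j$ and $\zeta_j$ be the Weierstrass functions
of a lattice with algebraic invariants and with complex multiplication by
an imaginary quadratic field $k_j$, and let
$\alpha_{j,1},\dots,\alpha_{j,n_j}\in\Qbar$ be linearly independent over
$k_j$.  Suppose that $k_1,\dots,k_r$ are distinct.  Let
$\beta_1,\dots,\beta_s\in\Qbar$ be linearly independent over $\bQ$.  Then
the $s+2(n_1+\cdots+n_r)$ numbers
\[
 e^{\beta_i},\quad \wp_j(\alpha_{j,l}),\quad \zeta_j(\alpha_{j,l})
 \qquad (1\le i\le s,\ 1\le j\le r,\ 1\le l\le n_j)
\]
are defined and algebraically independent over $\bQ$.
\end{cor}

For $r=1$, this is the case of complex multiplication of the Split
Semi-Elliptic LW Conjecture of Bertolin and Waldschmidt \cite[\S2]{BW}.

To obtain the corollary, let $\cE_j$ be the elliptic curve attached to
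$\wp_j$ and let $\tilde\cE_j$ be its universal vectorial extension.  In
suitable algebraic coordinates $(w,z)$ on $\Lie\tilde\cE_j$, the point
$\exp(w,z)$ has field of definition $\Qbar(\wp_j(z),\wp_j'(z),w+\zeta_j(z))$
when $z$ is not a period.  Take $G=\Gm^s\times\prod_j\tilde\cE_j^{n_j}$,
which satisfies $\Hom(G,\Ga)=0$, and take for $u$ the vector with
components $\beta_i$ and $(0,\alpha_{j,l})$.  Let $G'$ be a connected
algebraic subgroup tangent to $u$.  As the curves are pairwise
non-isogenous, the image of $G'$ in $\Gm^s\times\prod_j\cE_j^{n_j}$ is a
product of subgroups of these $r+1$ factors.  By the hypotheses of linear
independence, it is the whole product.  So $G/G'$ is a vector group, and
thus $G'=G$.  By the theorem, $\gamma$ is a generic point of $G$ over
$\Qbar$.  In particular no $\alpha_{j,l}$ is a period, and the corollary
follows.

The two hypotheses of Theorem \ref{intro:thm} are necessary, as we saw
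above.  On the other hand, we expect the restrictions in
\eqref{intro:eq:G} to be superfluous.  Our argument does not reach
abelian varieties without complex multiplication, nor non-split
extensions by a torus, and it gives no explicit value for $c$.

The proof uses an auxiliary function in several variables and
extrapolates between two points only.  It has three main ingredients.
The first one, in Section \ref{sec:not}, is a decomposition of $u$ into
directions along which, as for Siegel's $E$-functions, the growth of the
functions balances the denominators of their Taylor coefficients.
Abelian functions have order $2$ instead of $1$ but, along an eigenvector
of the complex multiplication, half of the primes make a negligible
contribution to the denominators.  For elliptic curves, such
divisibilities at supersingular primes were studied by Katz \cite{Ka}.
The use of $p$-th powers of derivations in Diophantine arguments goes
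back to D.~and G.~Chudnovsky \cite{CC} and was developed by Bost
\cite{Bo}; Herblot \cite{He} takes the density of the relevant primes
into account in the Schneider--Lang theorem.  The second ingredient, in
Section \ref{sec:interp}, is a Schwarz lemma for two points and weighted
multiplicities.  It shows that an initial form is small in certain
directions.  The third one, in Section \ref{sec:height}, is a sharpening
of the product formula which makes this partial information sufficient.
It rests on the absolute Siegel lemma of Roy and Thunder \cite{RT} and on
the fact that our directions are attached to distinct sets of primes.


\section{Notation and preliminary remarks}
\label{sec:not}

The hypotheses of Theorem \ref{intro:thm} are in force from now on.  Let
$\pr\colon G\to A$ be the projection.  Choose a hyperplane section
$\Theta$ of $A$, defined over $\Qbar$, which avoids $0$ and
$\pm\pr(\gamma)$ (it is empty if $A=0$), and put
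$\Omega=\pr^{-1}(A\setminus\Theta)$.  This is an affine open subset of
$G$.  It contains $0$ and $\pm\gamma$, and it is stable under translation
by $V$.

As $A$ has complex multiplication, it admits an endomorphism $\psi$ whose
characteristic polynomial on $H_1(A(\bC),\bQ)$ has simple roots.  Let
$\Phi$ be the set of eigenvalues of $\psi$ on $\Lie A$.  The set of all
roots is the disjoint union of $\Phi$ and of its complex conjugate.

We fix a finite Galois extension $K\subset\bC$ of $\bQ$ which contains
$\Phi$ and $\sqrt{-1}$, and over which the data \eqref{intro:eq:G}, as
well as $u$, $\Theta$, $\psi$ and $\xi_1,\dots,\xi_n$, are defined.  Put
$d=[K:\bQ]$.  For each place $v$ of $K$, we denote by $|\ |_v$ the
absolute value which extends the usual or the $p$-adic one on $\bQ$, and
we set $n_v=[K_v:\bQ_v]/d$.  We use the same conventions for other number
fields.  Let $v_0$ be the place given by the inclusion $K\subset\bC$, so
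that $n_{v_0}=2/d$.  If $v$ lies above a prime $p$ which is unramified in
$K$, we denote by $\sigma_v\in\Gal(K/\bQ)$ its Frobenius automorphism.

Put $\Psi_0=\Gal(K/\bQ)$, and let $\Psi_1,\dots,\Psi_m$ be all the
subsets of $\Psi_0$ with $d/2$ elements.  We have $d\ge2$ and $m\ge 2$.
For $\lambda\in\Phi$, the set of $\sigma\in\Psi_0$ with
$\sigma(\lambda)\in\Phi$ contains exactly one of $\sigma$ and
$\bar\sigma$ for each $\sigma$.  So it is equal to $\Psi_i$ for some
$i\ge1$, and we say that $\lambda$ has \emph{type} $i$.  Grouping the
eigenvectors of $\psi$ by type and lifting them to $\Lie G_1$, we write
\[
 u=u_0+u_1+\cdots+u_m,
\]
where $u_0\in(\Lie G_0)(K)$ and where, for $i\ge1$, the vector
$u_i\in(\Lie G_1)(K)$ projects to a sum of eigenvectors whose eigenvalues
have type $i$.  Some of the $u_i$ may be zero.  Let $\cD_i$ be the
invariant derivation attached to $u_i$.  For $z=(z_0,\dots,z_m)\in\bC^{m+1}$,
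we set
\[
 \varphi(z)=\exp_G(-z_0u_0-\cdots-z_mu_m).
\]
With $\un=(1,\dots,1)$, we thus have $\gamma+\varphi(\un+z)=\varphi(z)$.

We write the coordinate ring of $\Omega$ as $K[\Omega]=K[x_1,\dots,x_N]$
with functions $x_j$ vanishing at $0$, and we denote by $E_L$ its
subspace of polynomials of degree at most $L$ in $x_1,\dots,x_N$.  For
large $L$, the dimension of $E_L$ is a polynomial of degree $n$ in $L$.
Each space $E_L$ is given a basis, and the corresponding maximum norms
$\|\ \|_v$.  For $y\in K[\Omega]$, we have
\begin{equation}
 \label{not:eq:taylor}
 y\circ\varphi=\sum_{b\in\bN^{m+1}} y_bz^b\in K[[z]]
 \quad\text{where}\quad
 y_b=\frac{(-1)^{|b|}}{b!}(\cD^by)(0),
\end{equation}
with the usual multi-index notation.  We define the \emph{weight} of $b$,
or of the monomial $z^b$, by
\[
 \wt(b)=2b_0+b_1+\cdots+b_m.
\]
The \emph{order} $\ord f$ of a power series $f$ is the least weight of
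its monomials (infinite if $f=0$), and its \emph{initial form} is the sum
of its terms of that weight.

Our main parameter is a large integer $T$.  We always write
\[
 R=T^{1/2} \et U=T\log T.
\]
The symbols $O$ and $o$ refer to $T\to\infty$, all data independent of
$T$ being fixed.  We attach to each place $v$ radii
$r_v=(r_{0,v},\dots,r_{m,v})$ as follows.  If $v$ is Archimedean, then
$r_v=(R^2,R,\dots,R)$.  If $v$ lies above a prime $p$, then
\[
 r_{i,v}=\begin{cases}
  p^{-1/p} &\text{if $p\le T$, $p$ is unramified in $K$ and $\sigma_v\in\Psi_i$,}\\
  1 &\text{otherwise.}
 \end{cases}
\]
For a polynomial $F=\sum F_bz^b$ with coefficients in $K$ or in $E_L$, we set
\[
 \|F\|_v=\max_b\|F_b\|_v\,r_v^b.
\]
Finally, $\Delta$ denotes the closed polydisc of $\bC^{m+1}$ with center
$0$ and radii $(3R^2,3R,\dots,3R)$, and $|f|_\Delta$ is the supremum of
$|f|$ on $\Delta$.  The next three lemmas express the balance mentioned
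in the introduction.

\begin{lemma}
 \label{not:lemma:radii}
For $i=0,\dots,m$, we have $\sum_v n_v\log r_{i,v}=o(\log T)$.
\end{lemma}

\begin{proof}
Let $\sigma\in\Psi_0$ and let $k$ be the size of its conjugacy class.  If
this is the Frobenius class of $p$, then the places $v\mid p$ with
$\sigma_v=\sigma$ satisfy $\sum n_v=1/k$.  Such primes have density $k/d$
by Chebotarev's theorem.  So partial summation gives
\begin{equation}
 \label{not:eq:cheb}
 \sum_{p\le T}\ \sum_{v\mid p,\ \sigma_v=\sigma} n_v\frac{\log p}{p}
 =\Big(\frac1d+o(1)\Big)\log T.
\end{equation}
Thus the finite places contribute $-(|\Psi_i|/d+o(1))\log T$ to the sum
in the lemma, while the Archimedean ones contribute $(|\Psi_i|/d)\log T$.
\end{proof}

\begin{lemma}
 \label{not:lemma:finite}
Fix $y\in K[\Omega]$ and $c\ge1$.  There are numbers $\kappa_v\ge1$,
indexed by the finite places and almost all equal to $1$, with
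$\sum n_v\log\kappa_v=O(T)$, such that the coefficients in
\eqref{not:eq:taylor} satisfy $|y_b|_v\,r_v^b\le\kappa_v$ whenever
$\wt(b)\le cT$.
\end{lemma}

\begin{proof}
A non-zero integer multiple of each $\cD_i$ preserves the ring
$\cO_K[x_1,\dots,x_N]$.  So, for any fixed $v$, we may take
$\kappa_v=e^{O(T)}$, and we are free to discard finitely many primes.
Let $v\mid p$, let $\cO_v\subset K$ be its valuation ring, and put
$\cR=\cO_v[x_1,\dots,x_N]$.  We may assume that $p$ is unramified in $K$,
that the data \eqref{intro:eq:G} and $\psi$ extend to smooth group
schemes over $\cO_v$, and that $\cR$ is the ring of an affine open
neighborhood of the zero section.  We may also assume that $y\in\cR$,
that the $u_i$ and the eigenvectors which compose their projections are
integral at $v$, and that the roots of the characteristic polynomial of
$\psi$ remain distinct modulo $v$.

Let $I$ be the set of indices $i$ with $\sigma_v\notin\Psi_i$; it does
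not contain $0$.  Take $i\in I$ and let $X$ be the reduction modulo $v$
of one of the eigenvectors which compose the projection of $u_i$, say with
eigenvalue $\lambda$.  The $p$-th power $X^p$ of this invariant derivation
is again an invariant derivation, and its formation commutes with
homomorphisms.  So
\[
 \psi_*(X^p)=(\lambda X)^p=\sigma_v(\lambda)X^p.
\]
Since $\lambda$ has type $i$, we have $\sigma_v(\lambda)\notin\Phi$, and
therefore $X^p=0$.  As invariant derivations commute, taking $p$-th
powers is additive.  Hence the reduction of $\cD_i^p$ projects to $0$ on
$A$, and so it is the reduction of an invariant derivation $\cN_i$ tangent
to $V$.  In other words,
\[
 (\cD_i^p-\cN_i)\,\cR\subseteq p\,\cR\qquad(i\in I).
\]
The vector group $V$ acts on the affine variety $\Omega$.  So there is an
integer $l$, depending only on $y$, such that any product of $l$ invariant
derivations tangent to $V$ annihilates $y$.  Writing
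$\cD_i^p=\cN_i+(\cD_i^p-\cN_i)$ and expanding, we deduce that
$\cD^by\in p^k\cR$ with $k=\sum_{i\in I}\lfloor b_i/p\rfloor-l$.  The
exponent of $p$ in $b_i!$ is at most $\lfloor b_i/p\rfloor+b_i/(p^2-p)$.
Therefore
\[
 |y_b|_v\le p^{\,l+cT/(p^2-p)}\prod_{i\notin I}p^{b_i/p}.
\]
For $p\le T$, we may thus take $\kappa_v=p^{\,l+cT/(p^2-p)}$.  For the
other primes, the bound $|y_b|_v\le|b!|_v^{-1}$ allows us to take
$\kappa_v=p^c$ if $T<p\le cT$, and $\kappa_v=1$ if $p>cT$.  We conclude
because $\sum_{p\le cT}\log p=O(T)$ and $\sum_p(\log p)/(p^2-p)<\infty$.
\end{proof}

For each Archimedean place $v$, we fix an embedding of $K$ into $\bC$
inducing $v$ (the inclusion if $v=v_0$), and we use it to view series
over $K$ as complex series.

\begin{lemma}
 \label{not:lemma:arch}
Fix $L\ge1$ and an Archimedean place $v$.  There is an entire function
$\vartheta_v$ on $\bC^{m+1}$, independent of $T$, with $\vartheta_v(0)=1$,
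such that for each fixed $y\in E_L$ the series
$\vartheta_v\cdot(y\circ\varphi)$ is entire and bounded by $e^{O(T)}$ on
$\Delta$.  We may further require that $\vartheta_{v_0}(\un)\neq0$.
\end{lemma}

\begin{proof}
We extend scalars to $\bC$ through the given embedding.  A function
$y\in E_L$ is a sum of products of a character of $G_0$ by a regular
function $y'$ on $\Omega\cap G_1$.  A character gives a function
$e^{\beta z_0}$, which is bounded by $e^{O(T)}$ on $\Delta$.  Let
$\vartheta$ be a theta function with divisor $\Theta$, pulled back to
$\Lie G_1$ and normalized by $\vartheta(0)=1$.  If $k$ is large enough in
terms of $L$, the function $\vartheta^k\cdot(y'\circ\exp)$ is entire on
$\Lie G_1$.  It transforms like $\vartheta^k$ under the periods of $G_1$,
and it is a polynomial of bounded degree along $\Lie V$.  Since $\Lie G_1$
is the direct sum of $\Lie V$ and of the real span of the periods, its
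absolute value at a point $w$ is at most $\exp(c(1+\|w\|^2))$ for some
constant $c$.  We take $\vartheta_v(z)=\vartheta(-z_1u_1-\cdots-z_mu_m)^k$.
The last assertion holds because $\varphi(\un)=-\gamma\in\Omega$.
\end{proof}

We view an element $F$ of $E_L[z]$ as a function $F(z,g)$ on
$\bC^{m+1}\times\Omega(\bC)$.  We only need the following crude
multiplicity estimate.

\begin{lemma}
 \label{not:lemma:zero}
Fix $L\ge1$.  If $F\in E_L[z]$ is non-zero and has degree at most $T$ in
$z$, then $\ord F(z,\varphi(z))=O(T)$.
\end{lemma}

\begin{proof}
The one-parameter subgroup $s\mapsto(s,\exp_G(-su))$ is Zariski dense in
$\Ga\times G$.  Indeed, its closure is defined over $K$ by
\eqref{not:eq:taylor}, and so it maps onto $G$ by the hypothesis on $u$.
If it were a proper subgroup, it would meet $\Ga$ trivially and so it
would be the graph of a non-zero homomorphism from $G$ to $\Ga$.

For a Zariski dense one-parameter subgroup, Philippon's zero estimate
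\cite[Th\'eor\`eme 2.1]{Ph2} says the following.  Once $G$ is embedded in
a projective space, a polynomial of bidegree $(T,L_1)$ with $T,L_1\ge1$,
which is not identically zero on $\Ga\times G$, vanishes at the origin
along that subgroup to order at most $cTL_1^n$, where $c$ depends only on
the embedding.

Now choose $b$ with $|b|$ minimal such that $(\partial_z^bF)(s\un,g)$ is
not identically zero as a function of $(s,g)$.  Then $|b|\le T$.  By the
chain rule and the minimality of $|b|$, the restriction of
$\partial^b(F(z,\varphi(z)))$ to the line $z=s\un$ is
$(\partial_z^bF)(s\un,\exp_G(-su))$.  By the above, this vanishes to
order $O(T)$ at $s=0$.
\end{proof}


\section{Extrapolation estimate}
\label{sec:interp}

We first treat the case of two variables $z_0$ and $z_1$, with weights
$2$ and $1$ as above.  Throughout this section, we assume that $R\ge100$.

\begin{lemma}
 \label{interp:lemma}
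Let $j,k\in\bN$, and let $g$, $g^*$ be entire functions on $\bC^2$ with
\[
 \ord g(1+z_0,1+z_1)\ge j \et \ord g^*(z_0,z_1)\ge k.
\]
Then each coefficient of weight $j$ of the series $g(1+z_0,1+z_1)$ has
absolute value at most
\[
 16^{j+k}\big(R^{-(2j+4k)/5}\,|g^*|+|g-g^*|\big),
\]
where $|\ |$ stands for the supremum on the polydisc $|z_0|\le R^2$,
$|z_1|\le R$.
\end{lemma}

\begin{proof}
Let $Q(z_0,z_1)$ be the part of weight $j$ of $g(1+z_0,1+z_1)$.  For
$a\in\bC$ with $|a|=1$, consider the curve
\[
 \omega(s)=\big((1+2s)q(s)^2,\ q(s)\big)
 \quad\text{where}\quad q(s)=1-s+as^2.
\]
Its coordinates have expansions $1+(2a-3)s^2+\cdots$ and $1-s+\cdots$.  So
we have $g(\omega(s))=Q(2a-3,-1)s^j+\cdots$.  Since $q(0)=1$ and
$|q(s)|\ge1/2$ for $|s|\le1/4$, we get
\[
 Q(2a-3,-1)=\frac{1}{2\pi i}\int_{|s|=1/4}
   \frac{g(\omega(s))}{s^{j+1}q(s)^k}\,ds.
\]
Replacing $g$ by $g^*$ changes the right hand side by at most
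$4^j2^k|g-g^*|$.  The hypothesis on $g^*$ implies that
$g^*(\omega(s))/q(s)^k$ is entire.  So we may then move the contour to
the circle $|s|=\rho$ with $\rho=R^{2/5}/2\ge3$.  On that circle, we have
\[
 \rho^2/2\le|q(s)|\le2\rho^2\le R
 \et
 |(1+2s)q(s)^2|\le12\rho^5\le R^2.
\]
Hence the new integral contributes at most $2^k\rho^{-j-2k}|g^*|$.
Altogether, this gives $|Q(2a-3,-1)|\le B$, where
\[
 B=8^{j+k}\big(R^{-(2j+4k)/5}|g^*|+|g-g^*|\big).
\]
As this holds for each $a$ on the unit circle, the polynomial
$Q(2a-3,-1)$, of degree at most $j/2$ in $a$, has coefficients of
absolute value at most $B$.  Substituting $a=(z_0+3)/2$, we find that
those of $Q(z_0,-1)$ are at most $2^jB$ in absolute value.  Up to sign,
these are the coefficients of $Q$.
\end{proof}

We now return to $m+1$ variables and set
\[
 \epsilon=\frac{1}{5m}.
\]
Any $Q\in\bC[z]$ can be written uniquely in the form
\begin{equation}
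 \label{interp:eq:Q}
 Q=\sum_b c_b\,z_0^{b_0}z_1^{b_1}(z_2-z_1)^{b_2}\cdots(z_m-z_1)^{b_m},
\end{equation}
and we define
\[
 \|Q\|^*=\max_b|c_b|\,R^{\wt(b)+\epsilon(2b_0+b_1)}.
\]
This norm measures $Q$ on a polydisc which has been stretched in the
directions $(1,0,\dots,0)$ and $(0,1,\dots,1)$.

\begin{prop}
 \label{interp:prop}
Let $t,t_1\in\bN$, let $B>0$, and let $f$, $f^*$ be entire functions on
$\bC^{m+1}$.  Suppose that $\ord f(\un+z)=t_1$, that $\ord f^*\ge t$, and
that
\[
 \max\{|f|_\Delta,|f^*|_\Delta\}\le B
 \et
 |f-f^*|_\Delta\le R^{-t-t_1}B.
\]
Then the initial form $Q$ of $f(\un+z)$ satisfies
$\|Q\|^*\le 2\cdot16^{t+t_1}R^{4\epsilon(t_1-t)}B$.
\end{prop}

\begin{proof}
We use the coordinates $z_0$, $z_1$ and $z_i'=z_i-z_1$ $(2\le i\le m)$,
in which the point $\un$ becomes $(1,1,0,\dots,0)$.  In these coordinates,
the polydiscs of radii $(R^2,R,\dots,R)$ centered at $0$ and at $\un$ are
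contained in $\Delta$.  Write $Q$ as in \eqref{interp:eq:Q} and fix $b$
with $\wt(b)=t_1$.  Cauchy's inequalities give
\begin{equation}
 \label{interp:prop:eq1}
 |c_b|\le R^{-t_1}B.
\end{equation}
Put $j=2b_0+b_1$, $l=t_1-j$ and $k=\max\{0,t-l\}$.  Let $g(z_0,z_1)$ and
$g^*(z_0,z_1)$ be the coefficients of $(z_2')^{b_2}\cdots(z_m')^{b_m}$ in
$f$ and $f^*$.  They satisfy the hypotheses of Lemma \ref{interp:lemma},
with $|g^*|\le R^{-l}B$ and $|g-g^*|\le R^{-l-t-t_1}B$.  Since $j\le t_1$
and $j+t-t_1\le k\le t$, we obtain
\begin{equation}
 \label{interp:prop:eq2}
 |c_b|\le2\cdot16^{t+t_1}R^{-l-(2j+4k)/5}B
 \le2\cdot16^{t+t_1}R^{-t_1-j/5+4(t_1-t)/5}B.
\end{equation}
It remains to multiply \eqref{interp:prop:eq1} raised to the power
$1-5\epsilon$ by \eqref{interp:prop:eq2} raised to the power $5\epsilon$.
\end{proof}


\section{Two results on heights}
\label{sec:height}

Let $Q\in K[z]$ be a non-zero polynomial whose monomials all have weight
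$t$.  By Lemma \ref{not:lemma:radii}, the product formula applied to one
of its coefficients gives $\sum_vn_v\log\|Q\|_v\ge-o(t\log T)$.  We show
that there is a definite gain when the norm at $v_0$ is replaced by
$\|Q\|^*$.

\begin{prop}
 \label{height:prop}
If $T$ is sufficiently large then, for any $t\in\bN$ and any non-zero
$Q\in K[z]$ whose monomials all have weight $t$, we have
\[
 \frac2d\log\|Q\|^*+\sum_{v\neq v_0}n_v\log\|Q\|_v
 \ge\frac{\epsilon}{dm}\,t\log R.
\]
\end{prop}

We use the following form of the absolute Siegel lemma
\cite[Theorem 6.3]{RT}.  Let $(M_v)$ be an invertible $m\times m$ matrix
over the ad\`eles of a number field $K'$.  Then there exists a non-zero
$x\in\Qbar^m$ with
\begin{equation}
 \label{height:eq:RT}
 \prod_w\|M_vx\|_w^{n_w}\le c(m)\prod_v|\det M_v|_v^{n_v/m}.
\end{equation}
On the left, $w$ runs through the places of $K'(x)$ and $v$ is the place
of $K'$ below $w$.  The constant $c(m)$ depends only on $m$.  The idea of
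controlling forms of large degree by means of such a lemma comes from the
theory of slopes (see \cite{GR}).

\begin{proof}
For $x=(x_1,\dots,x_m)\in\Qbar^m$ and a place $w$ above $v$, put
\[
 N_w(x)=\max_{1\le i\le m}|x_i|_w/r_{i,v}.
\]
Put also $N^*_w=N_w$ if $v\neq v_0$, and
\[
 N_w^*(x)=\max\big\{R^{-1-\epsilon}|x_1|_w,\ R^{-1}|x_2-x_1|_w,\dots,
   R^{-1}|x_m-x_1|_w\big\}
\]
if $v=v_0$.  Define $H(x)=\prod_wN_w(x)^{n_w}$ and
$H^*(x)=\prod_wN^*_w(x)^{n_w}$, where $w$ runs through the places of any
number field containing $K(x)$.  Both heights are invariant under
$\Gal(\Qbar/K)$.  They satisfy $H(x)\le2R^{2\epsilon/d}H^*(x)$, and even
$H(x)\le2H^*(x)$ if some coordinate of $x$ is zero.

Over the field $K'=K(p^{1/p}\,;\,p\le T)$, the height $H^*$ is given by
an ad\`elic matrix.  By \eqref{height:eq:RT} and Lemma
\ref{not:lemma:radii}, there is therefore a non-zero $x\in\Qbar^m$ with
\begin{equation}
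 \label{height:prop:eq1}
 H^*(x)\le R^{-\delta+o(1)}
 \quad\text{where}\quad \delta=\frac{2\epsilon}{dm}.
\end{equation}
The product formula, applied to a non-zero coordinate of $x$, gives
$H(x)\ge R^{-o(1)}$.  So, for large $T$, no coordinate of $x$ is zero.

We claim that, for large $T$, the conjugates of $x$ over $K$ span
$\Qbar^m$.  Suppose that their span $W$ has dimension $l<m$.  Choose a
basis of $W$ among them, and let $y_I$ denote its $l\times l$ minors,
indexed by the subsets $I$ of $\{1,\dots,m\}$ with $l$ elements.  Take $I$
with $y_I\neq0$ and take $j\notin I$.  On $W$, the $j$-th coordinate is a
non-zero linear combination of the coordinates indexed by $I$.  So there
exists $i\in I$ such that $y_J\neq0$ for $J=(I\setminus\{i\})\cup\{j\}$.
Since $W$ is defined over $K$, the ratio $a=y_J/y_I$ belongs to $K^*$.
Writing $r_{I,v}=\prod_{k\in I}r_{k,v}$ and expanding the minors, we find
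\begin{equation}
 \label{height:prop:eq2}
 \prod_w\max\Big\{\frac{|y_I|_w}{r_{I,v}},\frac{|y_J|_w}{r_{J,v}}\Big\}^{n_w}
 \le l!\,H(x)^l\le R^{2\epsilon m/d}=R^{2/(5d)}.
\end{equation}
Set $\mu_v=\log(|a|_v\,r_{i,v}/r_{j,v})$.  By the product formula and
Lemma \ref{not:lemma:radii}, we have $\sum_vn_v\mu_v=o(\log T)$, and the
logarithm of the left hand side of \eqref{height:prop:eq2} is
\[
 \sum_vn_v\max\{0,\mu_v\}+o(\log T)=\frac12\sum_vn_v|\mu_v|+o(\log T).
\]
Let $v$ lie above a prime $p\le T$ unramified in $K$, and suppose that
$\sigma_v$ belongs to exactly one of $\Psi_i$ and $\Psi_j$.  Then $|a|_v$
is an integral power of $p$ while $r_{i,v}/r_{j,v}=p^{\pm1/p}$, and so
$|\mu_v|\ge(\log p)/p$.  At least two elements of $\Psi_0$ belong to
exactly one of these sets.  By \eqref{not:eq:cheb}, the left hand side of
\eqref{height:prop:eq2} is thus at least $T^{1/d-o(1)}=R^{2/d-o(1)}$.
This contradiction proves the claim.

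Let $x^{(1)},\dots,x^{(m)}$ be a basis of $\Qbar^m$ consisting of
conjugates of $x$.  Choose $b_0$ such that the coefficient
$Q_0(z_1,\dots,z_m)$ of $z_0^{b_0}$ in $Q$ is non-zero.  It is a form of
degree $t'=t-2b_0$.  The polynomial $Q_0(s_1x^{(1)}+\cdots+s_mx^{(m)})$ has
a non-zero coefficient $\alpha$, say that of $s_1^{k_1}\cdots s_m^{k_m}$,
where $k_1+\cdots+k_m=t'$.  For $w$ above a place $v\neq v_0$, we have
\[
 |\alpha|_w\le c_v\,\|Q\|_v\,r_{0,v}^{-b_0}\prod_{i=1}^mN^*_w(x^{(i)})^{k_i},
\]
where $c_v=m^{2t'}$ if $v$ is Archimedean and $c_v=1$ otherwise.  For
$v=v_0$, the expansion \eqref{interp:eq:Q} gives the same bound with
$\|Q\|_v$ replaced by $R^{-2\epsilon b_0}\|Q\|^*$.  We apply the product
formula to $\alpha$.  In view of \eqref{height:prop:eq1} and Lemma
\ref{not:lemma:radii}, the sum in the statement is at least
\[
 \Big(\frac{4\epsilon}{d}-o(1)\Big)b_0\log R+(\delta-o(1))\,t'\log R.
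\]
The terms $o(1)$ depend only on $T$, and $4\epsilon/d\ge2\delta$.  So this
is at least $(\delta/2)\,t\log R$ when $T$ is large.
\end{proof}

Our second result is a substitute for Liouville's inequality at a
transcendental point.  Fix an integer $M\ge1$ and a linear form
$\ell\colon\bC^M\to\bC$.  For a non-zero $y\in K^M$, put
\[
 h(y)=\sum_vn_v\log\|y\|_v\ge0
 \et
 \lambda(y)=\log\frac{\|y\|_{v_0}}{|\ell(y)|},
\]
with $\lambda(y)=\infty$ if $\ell(y)=0$.  Both quantities depend only on
the line $Ky$.  In the next statement, we omit the index of the sequences.

\begin{lemma}
 \label{height:lemma}
Let $k\ge1$.  Suppose that there is a sequence of real numbers
$U'\to\infty$ and, for each of its terms, linearly independent vectors
$s_1,\dots,s_k\in K^M$, such that
\begin{equation}
 \label{height:lemma:eq}
 h(s_j)/U'\to0 \et \lambda(s_j)/U'\to\infty \qquad(1\le j\le k).
\end{equation}
Then there is a sequence of integers $T\to\infty$ and, for each of its
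terms, a projector $\Pi$ of $K^M$ onto a coordinate subspace of dimension
at most $M-k$, with the following properties, where $U=T\log T$.
\begin{itemize}
 \item[(i)] The matrix of $\Pi$ satisfies
   $\sum_vn_v\log\max\{1,\|\Pi\|_v\}=o(U)$.
 \item[(ii)] For each fixed $c>0$, we have
   $\|\ell-\ell\circ\Pi\|\le e^{-cU}$ when $T$ is large enough.
 \item[(iii)] Along no subsequence are there non-zero vectors
   $y\in\Pi(K^M)$ with $h(y)=o(U)$ and $\lambda(y)\ge U/3$.
\end{itemize}
\end{lemma}

\begin{proof}
We may replace $k$ by the largest integer for which such sequences exist.
As \eqref{height:lemma:eq} is not affected by bounded factors, we may also
assume that $U'=U=T\log T$ with $T$ an integer.  Scale each $s_j$ so that
one of its coordinates is $1$.  Choose a coordinate subspace complementary
to the span of $s_1,\dots,s_k$, and let $\Pi$ be the projector onto it
along that span.  We have $y=\Pi y+\sum_j\mu_j(y)s_j$ for some linear forms
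$\mu_j$.  By Cramer's rule, the coefficients of $\Pi$ and of the $\mu_j$
have logarithmic Weil height $o(U)$.  This gives (i), and it gives (ii)
because $\ell-\ell\circ\Pi=\sum_j\ell(s_j)\mu_j$.

Suppose that vectors $y$ as in (iii) exist along a subsequence.  Let $h$
be the maximum of $1$, $h(y)$ and the $h(s_j)$.  Then the $k+1$ linearly
independent vectors $s_1,\dots,s_k,y$ satisfy \eqref{height:lemma:eq} with
$U'=(hU)^{1/2}$, against the maximality of $k$.
\end{proof}


\section{Construction of an auxiliary polynomial}
\label{sec:cons}

The first assertion of Theorem \ref{intro:thm} follows from the second.
In this section and the next, we suppose that the second one fails for
some $D$.  Then, for each integer $\nu\ge1$, there is a non-zero
$P_\nu\in\bZ[X_1,\dots,X_n]$ of degree at most $D$ with
\begin{equation}
 \label{cons:eq:P}
 |P_\nu(\xi_1(\gamma),\dots,\xi_n(\gamma))|\le e^{-\nu h_\nu}
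 \quad\text{where}\quad h_\nu=\log(2\|P_\nu\|).
\end{equation}
The left hand side is allowed to vanish.  Choose $y_0\in K[\Omega]$ with
$y_0(\gamma)\neq0$ such that each $y_0\xi_i$ lies in $K[\Omega]$.  The
functions $q_\nu=y_0^DP_\nu(\xi_1,\dots,\xi_n)$ are non-zero, and they
belong to $E_{L_0}$ for some $L_0$ independent of $\nu$.

The rational functions $x_j(g+g')$ on $\Omega\times\Omega$ are regular at
$(\gamma,0)$ and at $(\gamma,-\gamma)$.  So they admit a common
denominator $S\in K[\Omega]\otimes_KK[\Omega]$ which vanishes at neither
point.  Choose an integer $c_0\ge1$ such that $S$ and the products
$S(g,g')x_j(g+g')$ lie in $E_{c_0}\otimes E_{c_0}$.  We put
\[
 C=20dm^2,
\]
and we fix an integer $L\ge\max\{1,L_0\}$ such that $L'=c_0L$ satisfies
\begin{equation}
 \label{cons:eq:L}
 2(C+1)^{m+1}\big(\dim E_{L'}-\dim E_{L'-L_0}\big)\le\dim E_L.
\end{equation}
This is possible because the left hand side grows at most like $L^{n-1}$,
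while the right hand side grows like $L^n$.

Let $\ell$ be the evaluation at $\gamma$ on $E_{L'}\otimes_K\bC$.  When
$y$ runs through a basis of $E_{L'-L_0}$, the products $q_\nu y$ are
linearly independent elements of $E_{L'}$.  Each of them is the image of
$P_\nu$ under a fixed injective linear map.  So \eqref{cons:eq:P} gives
$h(q_\nu y)\le c\,h_\nu$ and $\lambda(q_\nu y)\ge\nu h_\nu-c$, with $c$
independent of $\nu$.  Thus Lemma \ref{height:lemma} applies with
$U'=\nu^{1/2}h_\nu$.  From now on, $T$ runs through the sequence provided
by that lemma, and $\Pi$ denotes the corresponding projector of $E_{L'}$.
By \eqref{cons:eq:L}, we have
\begin{equation}
 \label{cons:eq:rank}
 2(C+1)^{m+1}\rank\Pi\le\dim E_L.
\end{equation}
We also fix functions $\vartheta_v$ as in Lemma \ref{not:lemma:arch} for
the space $E_{L'}$, which contains $E_L$.

Let $(e_k)$ be the basis of $E_{L'}$.  There are $K$-linear maps
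$\Lambda_k\colon E_L\to E_{L'}$ such that
\[
 S(g,g')^L\,y(g+g')=\sum_k(\Lambda_ky)(g)\,e_k(g')\qquad(y\in E_L).
\]
We apply them coefficientwise and attach to each $F\in E_L[z]$ the series
\[
 \tF=\sum_k(\Lambda_kF)\cdot(e_k\circ\varphi)=\sum_b\tF_bz^b\in E_{L'}[[z]].
\]
It depends linearly on $F$, and it satisfies
\begin{equation}
 \label{cons:eq:ell}
 \ell(\tF)=S(\gamma,\varphi(z))^L\,F(z,\gamma+\varphi(z)).
\end{equation}
For $Y\ge0$, let $\cB(Y)$ be the finite set of polynomials $F\in E_L[z]$
whose monomials have weight at most $T$ and which satisfy
\[
 \|F\|_v\le1\quad(v\nmid\infty) \et \|F\|_v\le e^Y\quad(v\mid\infty).
\]
By Lemma \ref{not:lemma:arch}, for $F\in\cB(Y)$ and $v\mid\infty$, the
series $\vartheta_v\tF$ is entire and
\begin{equation}
 \label{cons:eq:growth}
 \sup_{z\in\Delta}\|(\vartheta_v\tF)(z)\|\le e^{Y+O(T)},
\end{equation}
uniformly in $Y$ and $F$.

\begin{lemma}
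 \label{cons:lemma}
Fix $c\ge1$.  There are numbers $\kappa_v\ge1$, almost all equal to $1$,
with $\sum_vn_v\log\kappa_v=o(U)$, having the following property.  For any
$Y\ge0$, any $F\in\cB(Y)$ and any $b$ with
$\wt(b)\le\min\{cT,\ord\Pi\tF\}$, we have
\[
 \|\Pi\tF_b\|_v\,r_v^b\le
 \begin{cases}
  \kappa_v &\text{if\, $v\nmid\infty$,}\\
  \kappa_ve^Y &\text{if\, $v\mid\infty$.}
 \end{cases}
\]
\end{lemma}

\begin{proof}
At the finite places, this follows from the ultrametric inequality, from
Lemma \ref{not:lemma:finite} applied to the functions $e_k$, and from
Lemma \ref{height:lemma}(i).  Let $v$ be Archimedean.  Since
$\vartheta_v(0)=1$ and $\wt(b)\le\ord\Pi\tF$, the vector $\Pi\tF_b$ is
also the coefficient of $z^b$ in $\Pi(\vartheta_v\tF)$.  So the estimate
follows from \eqref{cons:eq:growth}, Lemma \ref{height:lemma}(i) and
Cauchy's inequalities.
\end{proof}

This lemma bounds a coefficient only when those of smaller weight vanish.
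We therefore apply the box principle one coefficient at a time, in the
manner of Perelli and Zannier \cite{PZ}.

\begin{prop}
 \label{cons:prop}
For each sufficiently large $T$ in our sequence, there exists a non-zero
polynomial $F\in\cB(Y)$, with $Y=o(U)$, such that $\ord\Pi\tF\ge CT$.
\end{prop}

\begin{proof}
Let $B_v$ be positive numbers, almost all equal to $1$, and put
$B=\prod_vB_v^{dn_v}$.  By \cite[Ch.~V, \S1, Theorem 0]{La}, the number of
$a\in K$ with $|a|_v\le B_v$ for all $v$ is at most $\max\{1,c_KB\}$, and
it is at least $c_K^{-1}B$ if $B_v\in|K^*|_v$ for each finite $v$.  Here
$c_K$ depends only on $K$.

Let $M(t)$ denote the number of exponents $b$ with $\wt(b)\le t$.  Rounding
the numbers $r_v^{-b}$ down to elements of $|K^*|_v$ divides $B$ by at
most $\prod_{p\le T}p^d=e^{O(T)}$.  So, by Lemma \ref{not:lemma:radii},
there is a positive $\eta=o(U)$ such that, for all $Y\ge0$,
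\begin{equation}
 \label{cons:prop:eq1}
 \log|\cB(Y)|\ge d\,M(T)(\dim E_L)(Y-\eta).
\end{equation}

List the exponents of weight less than $CT$ by non-decreasing weight, and
attach to each $F\in\cB(Y)$ the corresponding list of vectors $\Pi\tF_b$.
If the lists of two polynomials agree before some exponent $b$, then Lemma
\ref{cons:lemma} applies at $b$ to their difference, which lies in
$\cB(Y+1)$.  Therefore, once the earlier entries are given, each
coordinate of $\Pi\tF_b$ takes at most $e^{d(Y+\eta)}$ values, after
enlarging $\eta=o(U)$ independently of $Y$.  Only $\rank\Pi$ of these
coordinates can be non-zero, and $M(CT)\le(C+1)^{m+1}M(T)$ for large $T$.
By \eqref{cons:eq:rank}, the logarithm of the number of lists is thus at
most
\[
 d\,M(CT)(\rank\Pi)(Y+\eta)\le\frac d2M(T)(\dim E_L)(Y+\eta).
\]
For $Y=4\eta$, this is smaller than the right hand side of
\eqref{cons:prop:eq1}.  So two distinct elements of $\cB(4\eta)$ have the
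same list, and we take for $F\in\cB(4\eta+1)$ their difference.
\end{proof}


\section{Proof of the main theorem}
\label{sec:proof}

We keep the assumptions of the previous section and, for each large $T$
in our sequence, we choose $F$ as in Proposition \ref{cons:prop}.  Put
\[
 \hF(z)=F(\un+z,\varphi(z))\in K[[z]].
\]
By Lemma \ref{not:lemma:zero}, this series is non-zero and its order $t_1$
satisfies $t_1=O(T)$.  Let $Q$ be its initial form, and set
\[
 t=\max\{CT,\ t_1-T\}=O(T).
\]
Consider the entire functions
\[
 f=\ell(\vartheta_{v_0}\tF) \et f^*=\ell\big(\Pi(\vartheta_{v_0}\tF)\big).
\]
By \eqref{cons:eq:growth} and Lemma \ref{height:lemma}(ii), we have, for
large $T$,
\begin{equation}
 \label{proof:eq1}
 \max\{|f|_\Delta,|f^*|_\Delta\}\le e^{o(U)}
 \et
 |f-f^*|_\Delta\le R^{-t-t_1},
\end{equation}
because $R^{t+t_1}=e^{O(U)}$.  Moreover, \eqref{cons:eq:ell} and analytic
continuation give, for $z$ near $0$,
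\[
 f(\un+z)=\vartheta_{v_0}(\un+z)\,S(\gamma,\varphi(z)-\gamma)^L\,\hF(z).
\]
So $f(\un+z)$ has order $t_1$, and its initial form is the product of $Q$
by the non-zero constant $\vartheta_{v_0}(\un)S(\gamma,-\gamma)^L$, which
does not depend on $T$.

\subsection*{Step 1.} We show that $\ord\Pi\tF\ge t$ when $T$ is large
enough.

Suppose that $t_0=\ord\Pi\tF$ is less than $t$ along a subsequence.  Since
$t_0\ge CT$, we then have $t_0<t_1-T$.  Choose $b$ of weight $t_0$ such
that $y=\Pi\tF_b$ is non-zero.  Lemmas \ref{cons:lemma} and
\ref{not:lemma:radii} give $h(y)=o(U)$.  As $h(y)\ge0$, the same estimates
at the places $v\neq v_0$ also give
\begin{equation}
 \label{proof:step1:eq1}
 \|y\|_{v_0}\ge R^{-t_0}e^{-o(U)}.
\end{equation}
Let $z$ be a point of the unit polydisc and put $w=z-\un$.  The function
\[
 s\longmapsto f(1+s^2w_0,1+sw_1,\dots,1+sw_m)
\]
vanishes to order at least $t_1$ at $s=0$, and the argument of $f$ stays
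in $\Delta$ for $|s|\le R$.  So Schwarz's lemma yields
$|f(z)|\le R^{-t_1}e^{o(U)}$.  By \eqref{proof:eq1}, the function $f^*$
satisfies the same bound on the unit polydisc.  Since $\ell(y)$ is the
coefficient of $z^b$ in $f^*$, we obtain $|\ell(y)|\le R^{-t_1}e^{o(U)}$.
Together with \eqref{proof:step1:eq1}, this gives
\[
 \lambda(y)\ge(t_1-t_0)\log R-o(U)\ge U/2-o(U),
\]
which contradicts Lemma \ref{height:lemma}(iii).

\subsection*{Step 2.} We estimate $Q$ at each place.

By Step 1, we have $\ord f^*\ge t$.  In view of \eqref{proof:eq1},
Proposition \ref{interp:prop} gives
\[
 \log\|Q\|^*\le4\epsilon(t_1-t)\log R+o(U).
\]
If $v$ is Archimedean, then $Q$ is the initial form of $\vartheta_v\hF$.
By Lemma \ref{not:lemma:arch}, the latter function is entire and bounded
by $e^{o(U)}$ on $\Delta$.  So $\log\|Q\|_v\le o(U)$.  If $v$ lies above a
prime $p$, then
\[
 \|F(\un+z)\|_v\le\max_b\|F_b\|_v\le
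 \begin{cases}
  p^{T/p}&\text{if $p\le T$,}\\
  1&\text{if $p>T$.}
 \end{cases}
\]
Using Lemma \ref{not:lemma:finite} for a basis of $E_L$, and the estimate
$\sum_{p\le T}(\log p)/p=\log T+O(1)$, we conclude that
\[
 \sum_{v\neq v_0}n_v\log\|Q\|_v\le U+o(U).
\]

\subsection*{Step 3.} We compare these bounds with Proposition
\ref{height:prop}.

Since $U=2T\log R$, we find for large $T$ that
\[
 \frac{\epsilon}{dm}\,t_1\le\frac{8\epsilon}{d}(t_1-t)+3T.
\]
As $\epsilon=1/(5m)$, this may be rewritten as
\begin{equation}
 \label{proof:step3:eq}
 t_1\le8m(t_1-t)+15dm^2T.
\end{equation}
The constants here no longer depend on $L$.  Because $t_1-t\le T$ and
$d,m\ge2$, we first get $t_1\le17dm^2T$.  Because $t_1\ge0$, the
inequality \eqref{proof:step3:eq} also gives
\[
 t\le t_1+2dmT\le18dm^2T.
\]
However, we have $t\ge CT=20dm^2T$.  So the polynomials $P_\nu$ of
\eqref{cons:eq:P} cannot exist for all $\nu$, and Theorem \ref{intro:thm}
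is proved.


\end{document}
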